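# Solitary waves on deep water with constant vorticity: from the Benjamin–Ono soliton to the Stokes corner

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional solitary gravity waves of arbitrary amplitude on infinitely deep water with constant vorticity γ ≠ 0. We assume no sign, symmetry or decay rate, and we allow overhangs and stagnation points. We prove that every such wave is a symmetric monotone wave of elevation, with speed strictly between g/γ and (3−√3)g/γ. Near the lower threshold there is exactly one wave of each speed. These waves continue along a curve to an extreme solitary wave with a 120° corner. Near the end of the curve, the speed no longer determines the wave.

## 1. Introduction

### The problem

Let the undisturbed current be $(\gamma y,0)$. Measure lengths in units of $g/\gamma^2$ and velocities in the signed unit $g/\gamma$. A wave of speed $c\in\mathbb R$, with fluid domain $\Omega$ and surface $S$, has a relative stream function satisfying

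$$
\Delta\psi=1\ \text{ in }\Omega,\qquad \psi=0,\ \ |\nabla\psi|^2+2y=c^2\ \text{ on }S,\qquad \nabla\psi-(0,y-c)\to0\ \text{ at infinity}.\tag{1}
$$

Let $\mathbb H=\{\zeta=\alpha+i\beta:\beta<0\}$. A **solitary wave** is a solution $\psi\in C^2(\Omega)\cap C^1(\overline\Omega)$ of (1) with $\Omega=Z(\mathbb H)$, where:

- $Z=X+iY$ is holomorphic in $\mathbb H$, and continuous and injective on $\overline{\mathbb H}$;
- $Z'$ is uniformly Hölder continuous and nonzero on $\overline{\mathbb H}$, and tends to 1 at infinity;
- $U=Y|_{\mathbb R}$ tends to zero at infinity, and $U\not\equiv0$.

### Previous results

Without vorticity there are no solitary gravity waves in deep water (Hur [H], Ifrim–Tataru [IT]). With constant vorticity, Shrira [Sh] formally derived the Benjamin–Ono equation for long waves, and Ifrim, Rowan, Tataru and Wan [IRTW] justified this approximation.

The best result I know for (1) is due to Rowan and Wan [RW]. For small $c-1>0$ they construct a solitary wave, unique among profiles close to the rescaled Benjamin–Ono soliton. For its continuation they leave four alternatives: unbounded speed, blow-up of a weighted norm, approach to the maximal height, or degeneration of the linearization. Larger waves have been computed numerically [DST].

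More is known in finite depth. The irrotational theory includes the extreme solitary wave [AT1], its 120° corner [AFT, P1], symmetry [CS] and nonuniqueness [P2]. Subcritical waves are excluded for unidirectional flows in [KLW]. When overhangs are allowed, supercriticality is proved for waves of elevation in [HW], and global branches are constructed in [HW, CWZ]. Overhanging solitary waves do exist in finite depth [DPMW].

For our sign of the vorticity, the theorem of Vărvărucă [V] allows an extreme wave to have either a 120° corner or a horizontal tangent. The finite-depth extreme waves of Kozlov and Lokharu [KL] come with this alternative. See [DY] for recent work on such degenerate points.

### New results

Throughout, $\varepsilon=c-1$ and $\rho(x)=4/(1+x^2)$.

**Theorem 1 (all solitary waves).** Every solitary wave satisfies
$$1<c<3-\sqrt3 .$$
After a horizontal translation, $S$ is the graph of a smooth, positive, even function $\eta$ with $\eta'<0$ for $x>0$. Moreover $\psi_y<0$ in $\overline\Omega$, and for an absolute constant $C$,
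$$3\varepsilon<\eta(0)<\frac{c^2}2,\qquad \eta(x)\le\frac{C\varepsilon}{1+\varepsilon^2x^2}.$$

**Theorem 2 (uniqueness near the threshold).** There is $\varepsilon_0>0$ such that for $0<\varepsilon<\varepsilon_0$ there is exactly one solitary wave of speed $1+\varepsilon$, up to translation. As $\varepsilon\to0$, $\varepsilon^{-1}\eta(\cdot/\varepsilon)\to\rho$ uniformly.

**Theorem 3 (the extreme wave).**

(a) The waves of Theorem 2 extend to a continuous, locally real-analytic curve $(\eta_\tau,c_\tau)$, $0<\tau<\infty$, of solitary waves with $2\eta_\tau(0)/c_\tau^2\to1$ as $\tau\to\infty$. In particular this ratio takes every value in $(0,1)$.

(b) Any sequence of solitary waves with crests at $\alpha=0$ and $2\eta_n(0)/c_n^2\to1$ has a subsequence along which $c_n\to c>1$ and $U_n$ converges uniformly. The limit defines a solution $\psi\in C^1(\overline\Omega)$ of (1). Its surface is the graph of an even continuous function $\eta$, smooth and nonincreasing for $x>0$, which obeys the decay bound of Theorem 1. At the crest,
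$$\eta(0)=\frac{c^2}2,\qquad \nabla\psi(0,\eta(0))=0,\qquad \lim_{x\to0\pm}\eta'(x)=\mp\frac1{\sqrt3}.$$

**Theorem 4 (nonuniqueness).** Along this curve the Morse index of the linearization (7) tends to infinity. There are $\tau_j\to\infty$ such that every neighbourhood of the wave at $\tau_j$ contains two solitary waves of the same speed that are not translates of each other.

The lower speed bound is sharp by Theorem 2. I do not claim that the upper bound is sharp or that all waves lie on one curve, and dynamical stability is not addressed.

### Cited tools

Besides standard elliptic, spectral and function theory, we use three results.

**(T1)** [AT2, B] The only nonzero, nonnegative, even $H^2$ solution of $|D|f+f=f^2/2$ is $\rho$. The $L^2$ kernel of $|D|+1-\rho$ is spanned by $\rho'$.

**(T2)** [CWW, Theorem 6.1] Let $\mathcal X,\mathcal Y$ be Banach spaces, and let $\mathcal O\subset\mathcal X$ be open with $0\in\partial\mathcal O$. Let $\mathcal F:\mathcal O\times(0,1)\to\mathcal Y$ be analytic, with $\mathcal F_h$ Fredholm of index zero at every zero $(h,\varepsilon)$. Suppose $(h_\varepsilon,\varepsilon)$, $0<\varepsilon<\varepsilon_0$, is a continuous curve of zeros on which $\mathcal F_h$ is invertible, with $h_\varepsilon\to0$ as $\varepsilon\to0$.

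Then it extends to a continuous curve of zeros, parametrized by $\tau\in(0,\infty)$, which has local analytic reparametrizations and lies off the initial curve for large $\tau$. Either
$$N=\|h\|+\operatorname{dist}(h,\partial\mathcal O)^{-1}+\varepsilon^{-1}+(1-\varepsilon)^{-1}$$
tends to infinity as $\tau\to\infty$, or some sequence on the curve has bounded $N$ and no convergent subsequence.

**(T3)** [K] Let $\mathcal X\subset\mathcal Y$ be continuously embedded Banach spaces. Let $G(\cdot,\tau):\mathcal X\to\mathcal Y$ be gradient maps with respect to a continuous scalar product on $\mathcal Y$, with $G,G_x$ continuous and $G(0,\tau)=0$. Suppose $G_x(0,\tau)$ is closed in $\mathcal Y$, Fredholm of index zero, and invertible for $\tau\ne\tau_0$ near $\tau_0$. Suppose also that 0 is an isolated eigenvalue at $\tau_0$, and that the number of negative eigenvalues near 0 differs on the two sides of $\tau_0$. Then $(0,\tau_0)$ is a limit of zeros of $G$ with $x\neq0$.

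## 2. The Babenko equation and a virial identity

Write $\Lambda=|D|$, and let $\mathcal P$ denote Poisson extension to $\mathbb H$. We use the formulas

$$
\begin{aligned}
\Lambda f&=\frac1\pi\,\mathrm{pv}\!\int\frac{f(\alpha)-f(s)}{(\alpha-s)^2}\,ds,\\
Q[f]&:=f\Lambda f-\tfrac12\Lambda (f^2)=\frac1{2\pi}\int\frac{(f(\alpha)-f(s))^2}{(\alpha-s)^2}\,ds,\\
T[f]&:=\tfrac12f^2\Lambda f-\tfrac12f\Lambda (f^2)+\tfrac16\Lambda (f^3)=\frac1{6\pi}\int\frac{(f(\alpha)-f(s))^3}{(\alpha-s)^2}\,ds,
\end{aligned}
$$

and abbreviate $Q=Q[U]$, $T=T[U]$.

Let $\mathfrak A$ be the algebra of holomorphic functions on $\mathbb H$ that are continuous on $\overline{\mathbb H}$ and vanish at infinity. An element of $\mathfrak A$ that is real on $\mathbb R$ is zero. If $f\in C_b^{1,\delta}(\mathbb R)$ vanishes at infinity, then $\mathcal Af=(\partial_\beta+i\partial_\alpha)\mathcal Pf$ belongs to $\mathfrak A$ and has boundary values $\Lambda f+if'$.

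For a solitary wave, the functions $Y-\beta$ and $\psi\circ Z-Y^2/2+cY$ are harmonic and $o(|\zeta|)$, with bounded boundary values. They are therefore Poisson integrals, which gives

$$
Z'=1+\mathcal AU,\qquad \psi\circ Z=\tfrac12Y^2-c\beta-\tfrac12\mathcal P(U^2).\tag{2}
$$

On $\mathbb R$, put
$$q=\sqrt{c^2-2U},\qquad b=c-U,\qquad p=-\partial_\beta(\psi\circ Z)=b-Q.$$
Bernoulli's condition becomes

$$
p^2=(c^2-2U)|Z'|^2.\tag{3}
$$

Set $F(r)=\varepsilon r^2/2-r^3/6$. Equation (4) below is the Babenko equation of [RW]. We derive it by the Riemann–Hilbert method used in [CSV].

**Lemma 1.** Every solitary wave satisfies
$$
\mathcal B(U,c):=(c^2-2U)\Lambda U+Q-T+F'(U)=0.\tag{4}
$$
Conversely, a nonzero solution $U\in H^2$ of (4) with $\inf(1+\Lambda U)>0$ defines a solitary wave through (2).

*Proof.* On $\mathbb R$, put $G_1=p+UZ'$ and $G_2=(c^2-2U)\overline{Z'}+2pU+U^2Z'$. Direct expansion gives
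$$
G_1=c+\tfrac12\mathcal A(U^2),\qquad G_2=c^2+\mathcal A(\tfrac13U^3+U^2-c^2U)+2\mathcal B,
$$
$$
G_2Z'-G_1^2=(c^2-2U)|Z'|^2-p^2.
$$
For a wave, (3) gives $G_2=G_1^2/Z'\in c^2+\mathfrak A$. The real function $\mathcal B$ then lies in $\mathfrak A$, so it vanishes.

Conversely, if $\mathcal B=0$, the real function $G_2Z'-G_1^2$ lies in $\mathfrak A$, which gives (3). The map $Z$ is injective because $\operatorname{Re}Z'>0$. The other conditions follow from (2). ∎

Put $k=c-c^2/2$, so that $b=k+q^2/2$. Since $X'=1+\Lambda U$ and $2F'(U)=q^2-b^2$, equation (4) says

$$
q^2X'=\tfrac12(q^2+b^2)-Q+T=\tfrac12b^2-k+p+T.\tag{5}
$$

We also need its kernel form. Define
$$
\begin{aligned}
E(r,t)&=\tfrac14(r-t)^2\big[c^2-r-t-\tfrac1{12}(r-t)^2\big],\\
\Phi(r,t)&=2\partial_rE=(c^2-2r)(r-t)+\tfrac12(r-t)^2-\tfrac16(r-t)^3,\\
A(r,t)&=-\partial_t\Phi=c^2-r-t-\tfrac12(r-t)^2 .
\end{aligned}
$$
Equation (4) and its linearization $\mathcal L=\mathcal B_U$ are

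$$
\frac1\pi\,\mathrm{pv}\!\int\frac{\Phi(U(\alpha),U(s))}{(\alpha-s)^2}\,ds+F'(U(\alpha))=0,\tag{6}
$$
$$
\mathcal L\phi=\frac1\pi\,\mathrm{pv}\!\int A(U(\alpha),U(s))\frac{\phi(\alpha)-\phi(s)}{(\alpha-s)^2}\,ds+(\varepsilon-U-2\Lambda U)\phi.\tag{7}
$$

Multiply (6) by $\phi U'$, with $\phi\in C_c^\infty$, and integrate. Since $E$ is symmetric, the first term becomes
$$
\frac1\pi\lim_{\xi\to0}\iint_{|\alpha-s|>\xi}\frac{(\phi(\alpha)\partial_\alpha+\phi(s)\partial_s)\,E(U(\alpha),U(s))}{(\alpha-s)^2}\,d\alpha\,ds.
$$
Integrate by parts. The boundary terms are $O(\xi)$, because there $E=O(\xi^2)$ and $\phi(\alpha)-\phi(s)=O(\xi)$. We obtain

$$
\int\phi'F(U)\,d\alpha+\frac1\pi\iint K_\phi(\alpha,s)\,E(U(\alpha),U(s))\,d\alpha\,ds=0,\tag{8}
$$
where
$$
K_\phi=\frac{\phi'(\alpha)+\phi'(s)}{(\alpha-s)^2}-2\,\frac{\phi(\alpha)-\phi(s)}{(\alpha-s)^3}.
$$

We have $K_\phi\in L^1(\mathbb R^2)$ whenever $\phi'\in C_c^\infty$. Indeed, $K_\phi$ is bounded by Taylor's theorem, and it is $O(|\alpha-s|^{-2})$. When both variables lie outside an interval containing $\operatorname{supp}\phi'$, it is zero if they are on the same side and $O(|\alpha-s|^{-3})$ otherwise.

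The next lemma is a Pohozaev argument that needs no decay rate.

**Lemma 2.** Let $U,F,E$ be any continuous functions with $U(\pm\infty)=\ell\in\mathbb R$ and $E(\ell,\ell)=0$. Suppose (8) holds for all $\phi\in C_c^\infty$. If $F(U)-F(\ell)$ does not change sign, it vanishes identically.

*Proof.* Take $0\le\chi\in C_c^\infty$ with $\chi(0)=1$, and let $\phi$ be a primitive of $\chi$. Put
$$
I(R)=\int\chi(\alpha/R)\big(F(U)-F(\ell)\big)\,d\alpha+\frac1\pi\iint K_\phi(\alpha,s)\,E(U(R\alpha),U(Rs))\,d\alpha\,ds.
$$
Testing (8) with $\phi(\cdot/R)-\phi(\cdot/R')\in C_c^\infty$ gives $I(R)/R=I(R')/R'$. The right side tends to zero as $R'\to\infty$, so $I\equiv0$. As $R\to\infty$, the double integral tends to zero by dominated convergence. Fatou's lemma finishes the proof. ∎

## 3. Speed and sign

Let $M=\sup U$.

**Proposition 3.** Every solitary wave satisfies $1<c<3-\sqrt3$, $U\ge0$, $3\varepsilon<M<c^2/2$ and $0<p<c$. Moreover,
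$$
p\ge\tfrac1{20}\quad\text{wherever } q^2\le\tfrac15\text{ and }X'\ge0.\tag{9}
$$

*Proof.* **Step 1: preliminary signs.** We have $Q>0$ everywhere and $p\to c$ at infinity. At a zero of $p$, (3) gives $q=0$. There $k=b=Q>0$, which forces $0<c<2$.

Consequently, if $c<0$ then $p<0$ everywhere. If $c\ge0$ then $U\le c$: for $c\le2$ this follows from $U\le c^2/2$, and for $c>2$ from $p>0$.

**Step 2: a negative minimum $m$ of $U$ satisfies $m>3\varepsilon$.** Evaluate all quantities at a minimum point $\alpha_0$. The fluid contains the half-plane $y<m$ and lies on one side of $S$, so $X'>0$ there. With $v=U(s)-m\ge0$ and the measure $d\nu=v\,ds/(\pi(\alpha_0-s)^2)$, we have
$$
\int d\nu=1-X'\in(0,1),\qquad \int v\,d\nu=2Q,\qquad \int v^2\,d\nu=-6T.
$$

Suppose $c\ge0$. Then $b>0$ and $v\le b$, so $Q\le b(1-X')/2$ and $p>bX'$. By (3), $q>b$. Hence $m(2\varepsilon-m)=q^2-b^2>0$, which gives $0>m>2\varepsilon>3\varepsilon$.

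Suppose $c<0$. The claim is equivalent to $b<3-2c$, so we may assume $b>0$. Since $p<0$ we have $Q>b$, and Cauchy–Schwarz gives $-T\ge\frac23Q^2$. The left side of (5) is positive, so
$$
b+\tfrac23b^2<\tfrac12(q^2+b^2)=b-k+\tfrac12b^2.
$$
Thus $b^2<3c^2-6c<(3-2c)^2$, as required.

**Step 3: the speed.** Recall that $F(U)=U^2(3\varepsilon-U)/6$. If $c\le1$, Step 2 shows that $F(U)<0$ wherever $U\ne0$, contradicting Lemma 2. So $c>1$, and Step 2 now gives $U\ge0$. If $M\le3\varepsilon$, then $F(U)$ is nonnegative and not identically zero, again contradicting Lemma 2. So $M>3\varepsilon$.

Suppose $c\ge2$. Then $p>0$. At a maximum of $U$ we have $X'>1$, so $q\le qX'=p<c-M$. This contradicts $2M=(c-q)(c+q)\ge2(c-q)$. Hence $c<2$, and $3(c-1)<M\le c^2/2$ gives $c<3-\sqrt3$.

**Step 4: a lower bound for $p$.** We now have $M<1$, $0.46<k<0.5$ and $|T|\le MQ/3$. At a point where $p\ge0$, $q^2X'\ge0$ and $q^2\le1/5$, we have $Q\le b\le0.6$. By (5),
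$$
p\ge k-\tfrac12b^2-T\ge0.46-0.18-0.2>\tfrac1{20}.
$$
This applies at any zero of $p$, since $q=0$ there. So $p$ has no zero. Therefore $0<p<c$ and $q>0$, and (9) holds. ∎

Since $Q-T\ge0$, equation (4) also gives

$$
q^2\Lambda U\le-\varepsilon U+\tfrac12U^2.\tag{10}
$$

## 4. Regularity and shape

Put $f(a)=M^{-1}U(a/M)$ and $\mu=\varepsilon/M\in(0,\frac13)$. Then $0\le f\le1$ and

$$
(c^2-2Mf)\Lambda f+MQ[f]-M^2T[f]+\mu f-\tfrac12f^2=0.\tag{11}
$$

**Lemma 4.** We have $|(q^3)'|\le4$, and $U$ and $f$ are bounded in $C^{2/3}(\mathbb R)$ by an absolute constant. If $c^2-2Mf\ge\kappa>0$ on $(a-r,a+r)$, then $|f^{(j)}(a)|\le C(j,\kappa,r)$ for all $j$. In particular every solitary wave is smooth.

*Proof.* By (3), $|(q^3)'|=3q|U'|\le3p<4$. This bounds $U=(c^2-q^2)/2$ in $C^{2/3}$, and also bounds $f$ when $M\ge1/4$.

Let $M<1/4$ and $L=\sup|U'|$. From (3) and (5),
$$
q^2|Z'-1|^2=Q^2+2(U-\varepsilon)Q-2T\le Q^2+3MQ.
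$$
The bound $|U(\alpha)-U(s)|\le\min(L|\alpha-s|,M)$ gives $Q\le LM$. Since $q^2\ge1/2$, we get $L^2/2\le L^2/16+3LM^2$. Thus $L\le7M^2$, that is, $|f'|\le7$.

For the higher derivatives, suppose $f$ is locally bounded in $C^\nu$, where $\nu\in\{\frac23,\frac76,\frac53,\dots\}$. For small $\xi$, the difference $f-f(\cdot+\xi)$ is locally $O(|\xi|^{2/3})$ in $L^\infty$ and $O(|\xi|^{1/2})$ in $C^{\nu-1/2}$. Its square and cube are therefore $O(|\xi|^{7/6})$ in $C^{\nu-1/2}$, which is integrable against $\xi^{-2}d\xi$.

After a smooth cutoff in $\xi$, the remaining parts of $Q[f]$ and $T[f]$ are polynomials in $f$ whose coefficients are convolutions of bounded functions with smooth kernels. So $Q[f]$ and $T[f]$ are bounded in $C^{\nu-1/2}$ on a smaller interval. By (11) and the local Schauder estimate for $\Lambda$, $f$ is locally bounded in $C^{\nu+1/2}$. Iterate. ∎

The case $\nu=2/3$ also shows that $Q$, and hence $p$, is bounded in $C^{1/6}(\mathbb R)$ by an absolute constant.

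**Proposition 5.** After a translation, $U$ is even and $U'<0$ on $(0,\infty)$.

*Proof.* We use moving planes directly on (6), in the spirit of [CLL]. Put $\kappa=(c^2/2-M)/2>0$. On $[0,M+\kappa]^2$ we have
$$A(r,t)\ge c^2-2\max(r,t)\ge2\kappa.$$
Write $\alpha^*=2\lambda-\alpha$, $U_\lambda(\alpha)=U(\alpha^*)$ and $w_\lambda=U_\lambda-U$.

Suppose the infimum of $w_\lambda$ on $(\lambda,\infty)$ equals $-\delta\in[-\kappa,0]$ and is attained at $\alpha_0>\lambda$. Put $r=U(\alpha_0)$ and $G=\Phi(r,\cdot)$. Subtract the equations (6) for $U_\lambda$ and $U$ at $\alpha_0$, using the identity $\Phi(r-\delta,t)=G(t+\delta)+2\delta(r-\delta-t)$. This gives
$$
I:=\frac1\pi\int\frac{G(U_\lambda(s)+\delta)-G(U(s))}{(\alpha_0-s)^2}\,ds=\delta\Big(\varepsilon-r+\frac\delta2-2\Lambda U(\alpha_0^*)\Big).
$$
For $s>\lambda$, let $J=(\alpha_0-s)^{-2}$ and $J^*=(\alpha_0-s^*)^{-2}<J$. Reflecting the part $s<\lambda$ of the integral gives
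$$
\begin{aligned}
\pi I={}&\int_\lambda^\infty\big[G(U_\lambda+\delta)-G(U)\big](J-J^*)\,ds\\
&+\int_\lambda^\infty\big[G(U_\lambda+\delta)-G(U_\lambda)+G(U+\delta)-G(U)\big]J^*\,ds\\
\le{}&-2\kappa\int_\lambda^\infty(w_\lambda+\delta)(J-J^*)\,ds-\frac{4\kappa\delta}{\alpha_0-\lambda}.
\end{aligned}
$$
We draw two conclusions.

(i) If $\delta=0$, then $w_\lambda\equiv0$.

(ii) If $\delta>0$, then $U(\alpha_0)>\varepsilon$, and $\alpha_0-\lambda$ has a positive lower bound independent of $\lambda$. Indeed, $r\le\varepsilon$ would give $\Lambda U(\alpha_0^*)\le0$ by (10), and hence $I\ge0$. The lower bound follows from $I\ge-C\delta$.

For large $\lambda$ we have $U<\min(\varepsilon,\kappa)$ on $(\lambda,\infty)$, so (ii) shows that $w_\lambda\ge0$ there. Let $\lambda_0$ be the infimum of the numbers beyond which this inequality holds for every $\lambda$. It is finite, because $U$ is not monotone on $\mathbb R$.

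There are $\lambda_n\uparrow\lambda_0$ for which $w_{\lambda_n}$ has a negative minimum on $(\lambda_n,\infty)$, and these minima tend to zero. By (ii), the minimum points accumulate at some finite $\alpha_0>\lambda_0$, where $w_{\lambda_0}=0$. By (i), $U$ is symmetric about $\lambda_0$. It is nonincreasing to the right of $\lambda_0$ by construction.

Translate so that $\lambda_0=0$. If $U'(\alpha_0)=0$ with $\alpha_0>0$, then $\mathcal LU'=0$ gives
$$
\int_0^\infty A(U(\alpha_0),U(s))\,|U'(s)|\,\big[(\alpha_0-s)^{-2}-(\alpha_0+s)^{-2}\big]\,ds=0,
$$
which is impossible. ∎

From now on $U$ is even and $X(0)=0$, so $X$ is odd in $\alpha$. Introduce
$$u=-\psi_y,\qquad P=\tfrac12(c^2-|\nabla\psi|^2)-y+\psi .$$
The function $P$ is the pressure. Maximum principles for it are a known tool (see [V]), but we must use one without knowing that $S$ is a graph.

**Proposition 6.** We have $P\ge0$ and $u>0$ in $\overline\Omega$, and $X'>0$ on $\mathbb R$. The function $u(Z(\alpha))=qX'/|Z'|$ is nondecreasing for $\alpha>0$.

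*Proof.* Let $B=\mathrm{Id}-D^2\psi$, which has trace 1. Then
$$\nabla P=B\nabla\psi-e_y,\qquad \Delta P=2\det B.$$
On $S$, write $Z'=|Z'|e^{i\theta}$, with tangent $\mathbf t=(\cos\theta,\sin\theta)$ and outer normal $\mathbf n=(-\sin\theta,\cos\theta)$. There $\nabla\psi=-q\mathbf n$, $u=q\cos\theta$ and $P=0$. Also $P_x=\psi_{yy}\psi_x-\psi_{xy}\psi_y=-q\,\partial_{\mathbf t}u$, so

$$
q\,\partial_{\mathbf t}u=\sin\theta\;\partial_{\mathbf n}P.\tag{12}
$$

We first show that $u>-1$. The function $u$ is harmonic, and its lower limit at infinity is positive. If $\inf u\le0$, the infimum is attained on $S$. It is not attained at the crest, where $X'>1$, so $\sin\theta\ne0$ at that point by Proposition 5. Then (12) gives $\nabla P=0$ there, that is, $B\mathbf n=-e_y/q$. By Hopf's lemma,
$$0>\partial_{\mathbf n}u=e_y\cdot(B-\mathrm{Id})\mathbf n=-(1+u)/q.$$
Hence $u>-1$ everywhere.

At an interior critical point of $P$ we have $B\nabla\psi=e_y$. The identity $B^2-B+(\det B)\,\mathrm{Id}=0$ then gives
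$$|\nabla\psi|^2\det B=-(1+u)<0.$$
So $P$ has no interior minimum. By (2), the function $\psi-y^2/2+cy$ and its gradient vanish at infinity. Thus $P=-y(1+o(1))+o(1)$ there, and $\liminf P\ge0$. It follows that $P\ge0$, and so $\partial_{\mathbf n}P\le0$ on $S$.

By (12), $u$ is nondecreasing along $S$ for $\alpha>0$. Therefore $q\cos\theta\ge q(0)>0$ on $S$. This gives $X'>0$, and the minimum principle gives $u>0$ in $\overline\Omega$. ∎

## 5. Bounds that are uniform over all waves

**Lemma 7.** For an absolute constant $\kappa_0>0$, we have $q(\alpha)\ge\kappa_0\min(1,|\alpha|)^{1/3}$.

*Proof.* The $C^{2/3}$ bound on $U$ gives $|Z'-1|\le C|\beta|^{-1/3}$. Hence $Z(\zeta)-\zeta$ is $\frac23$-Hölder on $\overline{\mathbb H}$ with an absolute constant.

Since $q$ is even and increases with $|\alpha|$, it suffices to treat $0<\alpha\le1$ with $q(\alpha)^2\le1/5$. Both $X$ and $U$ are monotone on $[0,\alpha]$, so (3) and (9) give
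$$
\frac{\alpha}{20\,q(\alpha)}\le\int_0^\alpha|Z'|\le\sqrt2\,|Z(\alpha)-Z(0)|\le C\alpha^{2/3}.\qquad∎
$$

**Proposition 8.** There are absolute constants $\mu_0,C>0$ such that every solitary wave has $\mu\ge\mu_0$ and $f(a)\le C/(1+a^2)$.

*Proof.* Take any sequence of waves. By Lemma 4, along a subsequence $(c_n,M_n,\mu_n)\to(c,M,\mu)$ and $f_n\to f$ locally uniformly. The limit is even and nonincreasing on $(0,\infty)$, with $f(0)=1$. Let $\ell=f(\infty)$.

By Lemmas 4 and 7, each derivative of $f_n$ is uniformly bounded on $|a|\ge2$. So $f$ satisfies (11) for $a>2$. As $a\to\infty$, the terms $\Lambda f$, $Q[f]$ and $T[f]$ tend to zero by dominated convergence. Therefore $\ell\in\{0,2\mu\}$.

After rescaling, (8) holds for $f_n$ with the functions $\mu_nr^2/2-r^3/6$ and $M_n^{-2}E(M_nr,M_nt)$ in place of $F$ and $E$. These are polynomials in all their arguments and parameters. Since $K_\phi\in L^1$, the identity passes to the limit.

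Suppose $\ell=2\mu$. The function $\mu r^2/2-r^3/6$ is strictly decreasing for $r\ge\ell$, so Lemma 2 gives $f\equiv2\mu\le2/3$. This contradicts $f(0)=1$. Hence $\ell=0$ and $\mu>0$.

The sequence was arbitrary, so $\mu\ge\mu_0>0$ for all waves. There is also an absolute $R$ such that $f(R)\le\mu$ for all waves. Otherwise a sequence with $f_n(n)>\mu_n$ would give $\ell\ge\mu_0$.

By (10) and $q^2<2$, we have $\Lambda f+\mu f/4\le0$ for $|a|\ge R$. The function $\varphi(a)=(1+a^2)^{-1}$ satisfies

$$
\Lambda\varphi=\frac{1-a^2}{(1+a^2)^2}\ge-\varphi.\tag{13}
$$

So $w=f-(1+R^2)\varphi(\mu a/4)$ satisfies $\Lambda w+\mu w/4\le0$ for $|a|\ge R$. It is nonpositive for $|a|\le R$ and tends to zero at infinity. At a positive maximum we would have $\Lambda w\ge0$, which is impossible. Hence $w\le0$. ∎

**Proof of Theorem 1.** Combine Propositions 3, 5, 6 and 8. The decay bound passes from $\alpha$ to $x=X(\alpha)$ because $|X(\alpha)|\le|\alpha|+C|\alpha|^{2/3}$. ∎

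If $q(0)\ge\kappa>0$, interpolation on unit intervals between Lemma 4 and Proposition 8 gives $|f^{(j)}(a)|\le C_{j,\kappa}(1+|a|)^{-1}$ for every $j$. Consequently:

$$
\text{the profiles } f \text{ of waves with } q(0)\ge\kappa \text{ form a precompact set in every } H^j.\tag{14}
$$

**Proof of Theorem 2.** Let $H^j_e$ denote the even functions in $H^j$. With $U(\alpha)=\varepsilon v(\varepsilon\alpha)$, equation (4) becomes
$$
((1+\varepsilon)^2-2\varepsilon v)\Lambda v+\varepsilon Q[v]-\varepsilon^2T[v]+v-\tfrac12v^2=0.
$$
The left side is a polynomial map $H^2_e\times\mathbb R\to H^1_e$. Its derivative at $(\rho,0)$ is $\Lambda+1-\rho$, which is Fredholm of index zero and, by (T1), invertible on even functions.

The implicit function theorem gives solutions $v_\varepsilon\to\rho$ with invertible linearization, unique in a fixed neighbourhood of $\rho$. They have $X'=1+O(\varepsilon^2)$. So they are solitary waves by Lemma 1, and $\varepsilon^{-1}\eta(\cdot/\varepsilon)\to\rho$ uniformly.

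Now take any sequence of solitary waves with $\varepsilon_n\to0$. Proposition 8 gives $M_n\to0$, so $q_n(0)\to1$. By (14), the functions $v_n=\mu_n^{-1}f_n(\cdot/\mu_n)$ are precompact in $H^2_e$. Every limit is a nonnegative solution of $\Lambda v+v=v^2/2$ with $v(0)\ge3$, so it equals $\rho$ by (T1). Thus $v_n=v_{\varepsilon_n}$ for large $n$, which proves uniqueness. ∎

## 6. Limits of waves and the Stokes corner

Take a sequence of waves with $\inf\varepsilon_n>0$. By Lemma 4 and Section 5, a subsequence has the following properties:

- $c_n\to c>1$ and $U_n\to U\not\equiv0$ uniformly;
- $Z_n\to Z$ locally uniformly on $\overline{\mathbb H}$, and smoothly away from 0;
- $p_n\to p$ locally uniformly, with $p\in C^{1/6}(\mathbb R)$.

Moreover $Z'=1+\mathcal AU$ tends to 1 at infinity, and $\operatorname{Re}Z'>0$ in $\mathbb H$.

**Lemma 9.** The limit satisfies $X'>0$ on $\mathbb R\setminus\{0\}$. If $q(0)>0$, it is a solitary wave and $U_n\to U$ in $H^2$.

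*Proof.* At a zero of $X'$ near which $Z$ is smooth, Hopf's lemma gives $U''=-\partial_\beta\operatorname{Re}Z'>0$. Since $U'\le0$ on $(0,\infty)$, a positive zero of $X'$ cannot also be a zero of $U'$. Hence $Z'\ne0$ on $\mathbb R\setminus\{0\}$.

By Proposition 6, $qX'/|Z'|$ is then nonnegative and nondecreasing on $(0,\infty)$. If $X'(\alpha_0)=0$ with $\alpha_0>0$, it follows that $X\equiv0$ on $[-\alpha_0,\alpha_0]$. By Schwarz reflection $Z$ is smooth near 0, and Hopf's lemma gives $U''(0)>0$. This is impossible at a maximum.

If $q(0)>0$, then (14) gives convergence in every $H^j$, and $X'(0)\ge1$. Now apply Lemma 1. ∎

**Proof of Theorem 3(b).** By Proposition 8 the sequence has $\inf\varepsilon_n>0$, so we obtain a limit as above with $q(0)=0$. By Lemma 9, $Z$ is injective and its boundary curve is a graph, smooth away from the crest. Evenness, monotonicity and the decay bound pass to the limit.

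Formula (2) defines a continuous $\psi$ that solves (1) smoothly away from the crest, with $P\ge0$. By (9) and Lemmas 4 and 7,

$$
p(0)\ge\tfrac1{20},\qquad q\asymp|\alpha|^{1/3},\qquad |(\log q)'|\le C/|\alpha|\qquad(0<|\alpha|\le1).\tag{15}
$$

Move the origin of the $z=x+iy$ plane to the crest. Then $P\ge0$ reads $|\nabla\psi|^2\le2(\psi-y)$, so $\nabla\psi$ is locally bounded. Integrating vertically from $S$ gives $|\psi|\le C|z|$. Using the inequality again, and integrating again, gives

$$
|\nabla\psi|\le C|z|^{1/2},\qquad|\psi|\le C|z|^{3/2}\qquad(|z|\le1).\tag{16}
$$

In particular $\psi\in C^1(\overline\Omega)$ and the crest is a stagnation point. It remains to find the angle.

**Step 1: asymptotic homogeneity.** We use a form of the monotonicity formula of Vărvărucă and Weiss [VW]. Let $t=\log|z|$, and let $\vartheta$ be the angle from the downward vertical. Since $|Z(\alpha)|$ has positive derivative for $\alpha>0$, the fluid is $\{|\vartheta|<\omega(t)\}$ for a smooth $\omega$.

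Write $\psi=e^{3t/2}v(t,\vartheta)$. Then $v$ is even in $\vartheta$, and
$$
v_{tt}+3v_t+\tfrac94v+v_{\vartheta\vartheta}=e^{t/2}.
$$
On $\vartheta=\omega$ we have $v=0$, $v_t=-\omega'v_\vartheta$ and $v_t^2+v_\vartheta^2=2\cos\omega$. Put
$$
W(t)=\int_0^{\omega}\big(v_t^2+\tfrac94v^2-v_\vartheta^2\big)\,d\vartheta-2\sin\omega.
$$
The boundary terms in $W'$ add up to $\omega'(v_t^2+v_\vartheta^2-2\cos\omega)=0$. Hence
$$
W'=\int_0^\omega(2e^{t/2}v_t-6v_t^2)\,d\vartheta\le\int_0^\omega(e^t-5v_t^2)\,d\vartheta.
$$
By (16), $W$ is bounded for $t<0$. So $v_t$ is square integrable there, which means

$$
\int_{\Omega\cap\{|z|<1\}}\big(z\cdot\nabla\psi-\tfrac32\psi\big)^2|z|^{-5}\,dx\,dy<\infty.\tag{17}
$$

**Step 2: nondegenerate blow-up.** The function $\Gamma=\log\big((i\zeta)^{1/3}Z'\big)$ has bounded imaginary part. Its real part is therefore the Poisson integral of its boundary values $\log(p|\alpha|^{1/3}/q)$. By (15), $\Gamma$ is bounded near 0.

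Also by (15), the boundary values of $\operatorname{Re}\Gamma(\lambda\,\cdot)$ are uniformly Hölder on compact subsets of $\mathbb R\setminus\{0\}$ as $\lambda\to0$. By the local form of Privalov's theorem, $\Gamma(\lambda\,\cdot)$ is equicontinuous on compact subsets of $\overline{\mathbb H}\setminus\{0\}$.

Put $Z_\lambda=\lambda^{-2/3}Z(\lambda\,\cdot)$. Every sequence $\lambda\to0$ thus has a subsequence along which $Z_\lambda\to Z_*$ in $C^1_{\rm loc}(\overline{\mathbb H}\setminus\{0\})$, where
$$|Z_*'|\asymp|\zeta|^{-1/3},\qquad |Z_*|\le C|\zeta|^{2/3}.$$

The functions $\Psi_\lambda=\lambda^{-1}\psi(Z(\lambda\,\cdot))$ are locally bounded by (16). They satisfy $\Delta\Psi_\lambda=\lambda^{1/3}|Z_\lambda'|^2$, and on $\mathbb R\setminus\{0\}$ we have $\Psi_\lambda=0$ and $\partial_\beta\Psi_\lambda=-p(\lambda\alpha)$. Elliptic estimates and uniqueness for the Cauchy problem give $\Psi_\lambda\to-p(0)\beta$ in $C^1_{\rm loc}(\overline{\mathbb H}\setminus\{0\})$.

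**Step 3: identification of the limit.** For compact $D\subset\mathbb H$, the part of (17) over $Z(\lambda D)$ tends to zero. It equals
$$
\int_D\Big(\frac{Z_\lambda}{Z_\lambda'}\cdot\nabla\Psi_\lambda-\frac32\Psi_\lambda\Big)^2\frac{|Z_\lambda'|^2}{|Z_\lambda|^5}\,d\alpha\,d\beta,
$$
where complex numbers are read as plane vectors. Since $p(0)>0$, we conclude that $\operatorname{Im}(Z_*/Z_*')=\frac32\beta$. As $|Z_*/Z_*'|\le C|\zeta|$, this forces $Z_*/Z_*'=\frac32\zeta$.

Hence $Z_*'=\sigma(i\zeta)^{-1/3}$. We have $\sigma>0$, because $Z'$ is positive on the imaginary axis by symmetry. Equation (3) gives $\frac32\sigma^3=p(0)^2$, so the limit does not depend on the subsequence. Therefore $\arg Z'(\alpha)\to\mp\pi/6$ as $\alpha\to0\pm$. ∎

We record that the extreme wave satisfies

$$
V:=\tfrac12c^2-U=\big(\tfrac34\sigma+o(1)\big)|\alpha|^{2/3}\ \text{ as }\alpha\to0,\qquad V\le C|\alpha|^{2/3}\ \text{ on }\mathbb R.\tag{18}
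$$

## 7. The global curve

At a solitary wave, $U\in H^\infty:=\bigcap_jH^j$ by (14). Differentiating the algebraic formulas for $Q$ and $T$ shows that
$$\mathcal L=q(\Lambda+\varepsilon/c^2)q+\mathcal R.$$
Here $\mathcal R$ is a finite sum of multiplications by functions $a\in H^\infty$ and commutators $[\Lambda,a]$, possibly multiplied by functions in $\mathbb R+H^\infty$. Multiplication by $a$ and $[\Lambda,a]$ are Hilbert–Schmidt from $H^{j+1}$ to $H^j$, as their Fourier kernels show.

Thus $\mathcal L:H^2_e\to H^1_e$ is Fredholm of index zero. On $L^2_e$ it is self-adjoint with domain $H^1_e$ and bounded below, and its essential spectrum lies in $(0,\infty)$. Its **Morse index**, the number of its negative eigenvalues counted with multiplicity, is therefore finite. The eigenfunctions lie in $H^\infty$.

**Proof of Theorem 3(a).** Write $U(\alpha)=c^2h(\alpha/c^2)$, so that $2h(0)=2\eta(0)/c^2$. Equation (4) becomes
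$$
\mathcal F(h,\varepsilon):=(1-2h)\Lambda h+Q[h]-c^2T[h]+\varepsilon h-\tfrac12c^2h^2=0.
$$
This is a polynomial map into $H^1_e$, and $\mathcal F_h$ is conjugate to $\mathcal L$ by a dilation. Let
$$
\mathcal O=\{h\in H^2_e\setminus\{0\}:\ \sup h<\tfrac12,\ \inf(1+\Lambda h)>0\}.
$$
By Lemma 1 and Theorem 1, the zeros of $\mathcal F$ in $\mathcal O\times(0,1)$ are exactly the normalized solitary waves. The waves of Theorem 2 have $\|h\|_{H^2}=O(\varepsilon^{1/2})$ and invertible linearization. So (T2) applies.

By Lemma 9 and the bound $c<3-\sqrt3$, the set $\mathcal K_\kappa$ of zeros with $\varepsilon\ge\kappa$ and $h(0)\le\frac12-\kappa$ is compact in $\mathcal O\times(0,1)$. Any set of zeros on which $N$ is bounded lies in some $\mathcal K_\kappa$. This excludes the second alternative in (T2), so $N\to\infty$. The curve therefore eventually leaves every $\mathcal K_\kappa$.

For large $\tau$ the curve lies off the initial branch, so Theorem 2 gives $\varepsilon_\tau\ge\varepsilon_0$. Hence $h_\tau(0)\to\frac12$. ∎

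## 8. Nonuniqueness

The strategy of deducing nonuniqueness from an unbounded Morse index is due to Plotnikov [P2].

**Proof of Theorem 4.** Define the bilinear form
$$
\mathfrak q_V(\phi,\chi)=\int V\big(\phi\Lambda\chi+\chi\Lambda\phi+\Lambda(\phi\chi)\big)\,d\alpha.
$$
We use it on linear combinations of $\varphi_t=t^{-1/3}\varphi(\cdot/t)$, with $\varphi$ as in (13). For these, the factor multiplying $V$ is $O((1+\alpha^2)^{-1})$.

At a solitary wave, with $V=c^2/2-U$, we have $A(U(\alpha),U(s))\le V(\alpha)+V(s)$. Since $\int\Lambda(\phi^2)=0$, formula (7) gives

$$
\langle\mathcal L\phi,\phi\rangle\le2\int VQ[\phi]+2\int V\Lambda(\phi^2)+\|\phi\|_2^2=\mathfrak q_V(\phi,\phi)+\|\phi\|_2^2.\tag{19}
$$

Let $\mathfrak q_*$ be the form with weight $|\alpha|^{2/3}$. Using $\Lambda|\alpha|^{2/3}=-\frac2{\sqrt3}|\alpha|^{-1/3}$ and (13), we find for every $t>0$ that
$$
\mathfrak q_*(\varphi_t,\varphi_t)=\int|\alpha|^{-1/3}\varphi^2\Big(2|\alpha|\,\frac{1-\alpha^2}{1+\alpha^2}-\frac2{\sqrt3}\Big)d\alpha<0,
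$$
because the first term in the parentheses is at most 1.

Scaling each of the three terms shows that $\mathfrak q_*(\varphi,\varphi_t)=O(t^{1/3})$ as $t\to0$. So, given $d\in\mathbb N$, we can fix $t$ so small that the matrix $\mathfrak q_*(\varphi_{t^i},\varphi_{t^j})$, $1\le i,j\le d$, is negative definite.

Take any sequence $\tau_n\to\infty$. By Theorem 3, a subsequence of the corresponding waves converges uniformly to an extreme wave. For that wave, (18) and dominated convergence give
$$
\mathfrak q_V(\varphi_{\lambda t^i},\varphi_{\lambda t^j})+\langle\varphi_{\lambda t^i},\varphi_{\lambda t^j}\rangle\longrightarrow\tfrac34\sigma\,\mathfrak q_*(\varphi_{t^i},\varphi_{t^j})\qquad(\lambda\to0).
$$
Fix $\lambda$ so that the matrix on the left is negative definite. It stays negative definite when $V$ is replaced by $V_n$ with $n$ large. By (19), the Morse index at $\tau_n$ is then at least $d$. This proves that the index tends to infinity along the curve.

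Let $\mathcal D$ be the set of $\tau$ at which $\mathcal F_h$ is not invertible. By local analyticity and the analytic Fredholm theorem, near each parameter value $\mathcal D$ is either discrete or everything. So the interior of $\mathcal D$ is both open and closed. It is empty, because $\mathcal F_h$ is invertible on the initial branch. Hence $\mathcal D$ has no accumulation point in $(0,\infty)$.

The index is locally constant off $\mathcal D$. It must therefore jump at points $\tau_j\in\mathcal D$ with $\tau_j\to\infty$.

The derivative $\mathcal F_h$ is symmetric in $L^2$ at every $h$, so $G(x,\tau)=\mathcal F(h_\tau+x,\varepsilon_\tau)$ is a family of gradient maps. The other hypotheses of (T3) at $\tau_j$ follow from Section 7. We obtain zeros $(h,\varepsilon_\tau)$ of $\mathcal F$ with $h\ne h_\tau$ and $(h,\tau)$ arbitrarily close to $(h_{\tau_j},\tau_j)$.

Since $\mathcal O$ is open, $h$ and $h_\tau$ are solitary waves of the same speed. Both have their unique crest at $\alpha=0$, and a domain determines its normalized conformal map. So their surfaces are not translates of each other. ∎
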